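\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{cor}[prp]{Corollary}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cl}{\mathcal}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\tm}{t_{\max}}
\newcommand{\pf}{\par\noindent{\it Proof:\/} }

\title{On slow facets and the cubic shape\\ of supercritical Ising droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber dynamics of the Ising model on $\Z^3$ at a fixed low temperature and in the limit of a vanishing magnetic field $h$. We follow a supercritical droplet up to times $e^{\lambda/h^2}$, the scale of the metastable relaxation. We show that it grows at a speed $e^{-\Theta(1/h)}$. We also show that, for all $\lambda$ in a large interval except for a set of vanishing measure, it is asymptotically a cube with sharp edges and corners. Its shape is therefore not that of the Wulff crystal. The proof combines low-temperature contour estimates with a subadditivity argument and a capacity-type bound on the time that a droplet can spend in a porous state.
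\end{abstract}

\section{Model and main results}

The pathwise approach to metastability asks for a description of the metastable state, for the law of its lifetime, and for the path along which the system leaves it. For the kinetic Ising model the third question concerns the shape of droplets. Bianchi, Gaudilli\`ere and Milanesi \cite{BGM} observe that at fixed temperature, even in the plane, it is essentially settled for the critical droplet only. Here we treat supercritical droplets in dimension three at low temperature.

We first recall the physical picture, which goes back to \cite{BCF}.
\begin{itemize}
\item A cube of plus spins with side $a$ has weight $\exp\{-2\beta(6a^2-ha^3)\}$. The critical side is close to $4/h$, and larger droplets tend to grow.
\item A face normal to a lattice axis is rigid. It advances only after a two-dimensional droplet of size $1/h$ has formed on it, which has a cost of order $\beta/h$.
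\item A face with any other orientation already carries steps and should move much faster.
\item Fast faces of a growing convex body disappear. Only the six slow ones should survive.
\end{itemize}
This raises two questions.
\begin{itemize}
\item[i.] At what speed does a supercritical droplet grow?
\item[ii.] Does it have a deterministic shape after a very large number of surface nucleations, and which one?
\end{itemize}
At fixed temperature the thermal fluctuations per site are much larger than the driving force $h$, and no description of the moving interface is available. One must also exclude that the growth is led by porous structures ahead of the bulk of the droplet.

Section~\ref{res} states the results and Section~\ref{lit} relates them to earlier work. Section~\ref{basic} collects our tools and Section~\ref{growth} contains the lower bounds on the growth. The two theorems are proved in Sections~\ref{pf1} and~\ref{pf2}.

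\subsection{Growth speed and growth shape}\label{res}

Each site $x$ of $\Z^3$ has a Poisson clock of rate one. When it rings, the spin at $x$ is set to $+1$ with probability
$$\Bigl(1+\exp\Bigl\{-2\beta\Bigl(h+\sum_{y\sim x}\sigma_y\Bigr)\Bigr\}\Bigr)^{-1}$$
and to $-1$ otherwise. All our processes use the same clocks and uniform variables, indexed by $t\in\mathbb R$. We call $\eta$ the equilibrium process, obtained by starting from plus spins at time $-\infty$. Distances are in supremum norm, $Q_\rho(x)$ is the ball of radius $\rho$ around $x$ in $\Z^3$, and $Q_\rho=Q_\rho(0)$.

A nearest-neighbour cluster of plus spins is {\it supercritical\/} if it has at least $(4/h)^3$ sites. For a process $X$ we set
$$\cl D_t=\{x\in Q_t: x\hbox{ belongs to a supercritical cluster of }X_t\}.$$
The window $Q_t$ is much larger than the droplet. It only hides nucleations that occur far away. In what follows $\beta_0,K,c,C$ are absolute positive constants.

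\medskip\noindent{\bf Hypotheses $(H)$:} {\it The inverse temperature $\beta\ge\beta_0$ is fixed and $h$ goes to $0$. The process $X$ starts from plus spins on a set $A$ and minus spins elsewhere, with $Q_{K/h}\subset A\subset Q_{1/h^2}$.}

\begin{thm}\label{speed}
Under $(H)$, with a probability that goes to one, for all $t\in[e^{2C\beta/h},e^{15\beta/h^2}]$,
$$X_t\ge\eta_t\ \hbox{ on }Q_{te^{-C\beta/h}}\qquad\hbox{and}\qquad \cl D_t\subset Q_{te^{-c\beta/h}}.$$
\end{thm}

\noindent{\bf Comments:}
\begin{itemize}
\item[i.] The order $\beta/h$ of the logarithm of the speed is the one predicted by two-dimensional nucleation.
\item[ii.] For large $\beta$, the heuristics of \cite{SS} give the relaxation time $e^{\lambda_c/h^2}$ with $\lambda_c\approx16\beta$. Our time interval stops a little earlier, so that no second droplet appears in the window.
\end{itemize}

\begin{thm}\label{cube}
Under $(H)$ there are sets $\cl N_h\subset[\beta,15\beta]$ of Lebesgue measure at most $h\ln^3(1/h)$, and deterministic radii $R=R_h(\lambda)$, such that for all $\epsilon>0$ and with $t=e^{\lambda/h^2}$,
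$$\lim_{h\to0}\ \P\Bigl(X_t\ge\eta_t\hbox{ on }Q_{(1-\epsilon)R}\ \hbox{ and }\ \cl D_t\subset Q_{(1+\epsilon)R}\Bigr)=1,$$
uniformly in $\lambda\in[\beta,15\beta]\setminus\cl N_h$ and in $A$.
\end{thm}

\noindent{\bf Comments:}
\begin{itemize}
\item[i.] In particular $\cl D_t/R$ converges in probability to $[-1,1]^3$ for the Hausdorff distance. The limit depends neither on $\beta$ nor on the initial shape.
\item[ii.] For large fixed $\beta$ the Wulff crystal is not a cube. Indeed, by \cite{CK}, the entropic correction to the zero-temperature surface tension vanishes in the axis directions and not in the diagonal ones. Growth shape and equilibrium shape are thus different.
\item[iii.] The set $\cl N_h$ comes from a pigeonhole argument. We expect that it can be taken empty, but we do not prove this.
\item[iv.] We prove nothing on subcritical droplets, on dimension two, or on temperatures close to the roughening point.
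\end{itemize}

\subsection{The temperature issue}\label{lit}

Droplet shapes are well understood when the temperature goes to zero at fixed field. Koteck\'y and Olivieri \cite{KO1,KO2} found two-dimensional models in which they differ from the Wulff shape. The three-dimensional Ising model was treated in finite volume by Ben Arous and Cerf \cite{BC}, and nucleation and growth in infinite volume were analysed in \cite{DS,CM}. In that regime the motion is governed by energy barriers between individual configurations.

At fixed temperature, Schonmann and Shlosman \cite{SS} computed the relaxation time in the plane, and \cite{GMV} proved its exponential law in finite volume by the method of \cite{BGM}. Bodineau, Graham and Wouts \cite{BGW} bounded the relaxation time from above in any dimension, for the dilute model. These works drive the droplet through a prescribed family of shapes. In dimension $d$ this gives a lower bound $e^{-o(1/h^{d-1})}$ on the speed, and no information on the shape actually taken. Slow layer-by-layer motion has been established for solid-on-solid surfaces near a wall \cite{CeM,GL2}. To our knowledge, no growth shape was known for Ising droplets at fixed positive temperature.

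We use several known ideas. The censoring inequality is due to Peres and Winkler \cite{PW}. Chaining a sequence of nearby equilibria by monotonicity is done in \cite{MT} and, with weak Poincar\'e inequalities, by Ganguly and Gheissari \cite{GG}. Our facet estimate rests on Dobrushin's walls \cite{Do}. Lemma~\ref{dens}(b) is a minimal section argument in the spirit of \cite{BIV}. The use of subadditivity in law follows Hammersley \cite{Ha}. What is new is:
\begin{itemize}
\item the identification of the growth shape and of the order of the growth speed, on the time scale of the metastable relaxation;
\item a bound on the time that a supercritical cluster can spend in a region without creating bulk plus phase there (Proposition~\ref{foam});
\item a flow that translates a tilted front at fixed temperature, with a congestion much smaller than the barrier on a facet (Proposition~\ref{step}).
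\end{itemize}

\section{Basic definitions and properties}\label{basic}

We set $L=1/h$, $r=L^{1/10}$, $\ell=L^3$ and $\delta=10^{-3}$, and we omit integer parts. We write $\poly$ for quantities bounded by a power of $L$. The constants $c,C$ are absolute and may change from line to line. All statements are for $\beta$ large, and then $L$ large.

\subsection{Decreasing laws}

An {\it environment\/} $\xi$ consists of a set $\Lambda$ of free sites, frozen spins outside $\Lambda$, and a field $g:\Lambda\to[0,h]$, equal to $h$ unless otherwise stated. We identify a configuration with its set $P$ of plus sites. Let $\partial P$ be the set of plaquettes dual to disagreeing bonds with a free endpoint, and
$$\F_\xi(P)=|\partial P|-g(P\cap\Lambda),\qquad \omega_\xi(P)=e^{-2\beta\F_\xi(P)},\qquad\mu_\xi=\omega_\xi/Z_\xi .$$
For $U\subset\Lambda$ used as a set of sites to be flipped, $\partial U$ is its whole plaquette boundary. Two plaquettes are adjacent if they share a vertex. We often use the following count.
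\begin{quote}
$(*)$ Fix a set $\cl P$ of plaquettes in a region of polynomial volume. There are at most $C^{n+|\cl P|}$ sets of $n$ plaquettes each of whose components touches $\cl P$ or has diameter larger than $r$.
\end{quote}

The coupling preserves the order between initial conditions and between environments. For finite $\Lambda$ we call $Y^\xi$ the stationary process. We use three standard facts \cite{Ma}. Information travels at bounded speed, up to exponentially small probabilities. On $k$ free sites all initial conditions coalesce in unit time with probability at least $e^{-C\beta k}$. In a subset of a box of polynomial size whose smallest face has area $a$, the mixing time is at most $\poly\cdot e^{C\beta a}$.

A measure $\nu$ is {\it decreasing\/} if $\nu/\mu_\xi$ is a decreasing function. The point mass at the minus configuration is decreasing. The property is preserved by mixtures, by restriction to a decreasing event, by conditioning on some spins, and by raising the frozen spins. By reversibility it is also preserved by the dynamics, possibly killed on entering an increasing set. A decreasing probability is dominated by $\mu_\xi$, by the FKG inequality. By \cite{PW}, if the initial law is decreasing, then suppressing updates according to a deterministic schedule lowers the law stochastically.

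\begin{lmm}\label{peierls}
Let $\nu$ be a decreasing probability, $Q\subset\Lambda$, and $\Gamma$ a set of oriented bonds $(x,y)$ with $x\in Q$. Let $A_\Gamma$ be the event that $\sigma_x=+1$ and $\sigma_y=-1$ for all of them. Let $\cl C$ be the union of the plus clusters of $\sigma|_Q$ that contain these sites $x$, and $b$ the number of bonds from $\cl C$ to plus sites outside $Q$. Then
$$\nu\bigl[{\bf 1}_{A_\Gamma}e^{-2\beta(h|\cl C|+b)}\bigr]\le e^{-2\beta|\Gamma|}.$$
\end{lmm}
\pf Condition on the spins outside $Q$. As in \cite{ES}, open each agreeing bond of $Q$ independently with probability $1-e^{-2\beta}$. On $A_\Gamma$, flip the open clusters of the sites $x$. They are contained in $\cl C$, and the map is injective. It leaves the joint weight of the bonds of $Q$ unchanged and does not decrease the density of $\nu$. The field and the bonds leaving $Q$ cost at most $e^{2\beta(h|\cl C|+b)}$, and each bond of $\Gamma$ that leaves $Q$ gains $e^{2\beta}$. In the image the other bonds of $\Gamma$ are agreeing and closed, which has conditional probability $e^{-2\beta}$ for each.\qed

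\medskip
A plus cluster is {\it subcritical\/} if it has fewer than $64L^3$ sites and none of them is frozen. A {\it nucleation\/} is a flip that merges subcritical clusters into a supercritical one.

\begin{cor}\label{nuc}
Under a decreasing probability, a given site lies in a subcritical cluster of diameter at least $s\ge1$ with probability at most $e^{-\beta s/2}$. The mean nucleation rate at a given site is at most $e^{-63\beta L^2}$.
\end{cor}
\pf The outer boundary $\gamma$ of a subcritical cluster $\cl C$ is connected and $|\gamma|\ge6|\cl C|^{2/3}$. Hence $h|\cl C|\le\frac23|\gamma|$. By Lemma~\ref{peierls}, a given family of such boundaries is present with probability at most $\prod e^{-2\beta|\gamma|/3}$. Just before a nucleation, the at most six clusters involved have $\sum|\gamma|\ge6(64L^3-1)^{2/3}\sim96L^2$. Summing over the boundaries gives both bounds.\qed

\subsection{Skeletons}

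In this subsection $\Lambda$ is a box of polynomial size whose two shortest sides are at most $CL$. Thus $h|U|\le C|\partial U|$ for $U\subset\Lambda$. A {\it contour\/} is a component of $\partial P$. It is {\it small\/} if its diameter is at most $r$. In our environments small contours are always closed. Erasing them gives the {\it skeleton\/} $E$. Let $W_\xi(E)$ be the total weight of the configurations with skeleton $E$.

The field is negligible inside a small contour, so the low-temperature cluster expansion converges; see \cite{KP} and \cite[Chapters 5 and 7]{FV}. Sharing the weight of each cluster among its sites gives
$$\ln W_\xi(E)=-2\beta\F_\xi(E)+\sum_{x\in\Lambda}\psi(x).$$
Here $\psi(x)$ depends on the {\it data\/} $(\Lambda,E,g)$ as follows.
\begin{itemize}
\item[(E1)] $|\psi|\le1$. If the data within distance $k$ of $x$ are a translate of other data within distance $k$ of $x'$, then $|\psi(x)-\psi(x')|\le Ce^{-4k}$.
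\item[(E2)] At zero field, $\psi$ is unchanged when $E$ is replaced by its complement. Modifying the field at distance at least $k\ge0$ from $x$ changes $\psi(x)$ by at most $Che^{-4k}$.
\item[(E3)] Suppose that two sets of data agree outside $Q_\rho(x)$. Then the two Gibbs measures, conditioned on their skeletons and restricted to the complement of $Q_{\rho+r}(x)$, are within $e^{-r}$ in total variation.
\end{itemize}
The expansion remains valid if the cutoff $r$ is replaced by any cutoff at most $L/100$.

\begin{lmm}\label{quasi}
Fix a set $\cl P$ of plaquettes and $s>0$. Except with $\mu_\xi$-probability $e^{-2\beta s}$,
$$\F(E)\le\F(E\triangle U)+\frac C\beta\bigl(|\partial U|+|\cl P|\bigr)+s$$
for all $U\subset\Lambda$ such that each component of $\partial U$ touches $\cl P$ or has diameter larger than $r$.
\end{lmm}
\pf Fix $U$. Let $F$ be the skeleton of $E\triangle U$ and $k$ the total area of the erased contours, which all touch $\partial U$. Then $\F(F)\le\F(E\triangle U)-k/2$. By (E1) and (E2), the sums of $\psi$ for $E$ and for $F$ differ by at most $C(|\partial U|+k)$. By $(*)$, at most $C^{|\partial U|+k}$ skeletons $E$ give the same $F$ and $k$. Hence $\mu_\xi[e^{2\beta(\F(E)-\F(E\triangle U))}]\le C^{|\partial U|}$. Apply Markov's inequality and sum over $U$ with $(*)$.\qed

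\begin{lmm}\label{dens}
{\rm(a)} Let $r\le\rho\le L$. Except with probability $\poly\cdot e^{-\beta\rho^2}$, each cube of side $\rho$ contains at most $C\rho^2$ plaquettes of $\partial E$.

{\rm(b)} Let $\delta L\le\rho\le L$ and $Q_\rho(x)\subset\Lambda$. Except with probability $e^{-c\beta\rho}$, if there is a minus path from $Q_{\rho/4}(x)$ to the complement of $Q_{\rho/2}(x)$, then $|Q_\rho(x)\setminus E|\ge c\rho^3$.
\end{lmm}
\pf For (a) take $U=Q\setminus E$, $\cl P=\partial Q$ and $s=\rho^2$ in Lemma~\ref{quasi}, where $Q$ is the intersection of the cube with $\Lambda$.

For (b), stop the path when it leaves $Q_{\rho/2}(x)$. It crosses no contour, so it lies outside $E$. For $\rho/2<j\le\rho$, let $U_j$ be its component in $Q_j(x)\setminus E$. The components of $\partial U_j$ have diameter larger than $r$, and $|\partial U_j|\ge\rho/2$. Let $a_j$ be the number of plaquettes of $\partial U_j$ that are not in $\partial E$. For $j<\rho$ we have $a_j\le|U_{j+1}|-|U_j|$. Filling $U_j$ lowers $\F$ by at least $|\partial U_j|-2a_j$. Lemma~\ref{quasi}, with $\cl P=\emptyset$ and $s=\rho/10$, gives $a_j\ge|\partial U_j|/4\ge|U_j|^{2/3}$. It follows that $|U_\rho|\ge c\rho^3$.\qed

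\subsection{Plus phase and shields}

Let $Y^{\pm,\rho,x}$ be the stationary processes in $Q_\rho(x)$ with $\pm$ boundary conditions, so that $Y^{-,\rho,x}\le\eta\le Y^{+,\rho,x}$. Let $X^+$ be the process on $\Z^3$ started from plus spins at time $0$. We use three remarks repeatedly.
\begin{itemize}
\item[(C1)] Suppose that, under a Gibbs measure with field $h$ in a cube $Q$, a minus path joins $y$ to the outside of $Q$ with probability at most $p$. Explore the minus clusters that meet the outside of $Q$. By FKG, the probability of $\sigma_y=+1$ is at least its value for plus boundary conditions on $Q$, minus $p$.
\item[(C2)] Two ordered processes disagree at $y$ with a probability equal to the difference of their probabilities of a plus at $y$.
\item[(C3)] Suppose that two stationary processes have the same field at $y$, and disagree at $y$ and at each neighbour with probability at most $p$. Then they agree at $y$ throughout $[0,T]$, except with probability $C(1+T)p$. Indeed, a disagreement is created only by a ring at $y$ next to an existing one.
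\end{itemize}

\begin{lmm}\label{plus}
Let $r\le\rho\le\poly$. Except with probability $\poly\cdot(1+T)e^{-c\beta\rho}$, we have $Y^{+,\rho,x}=\eta$ on $Q_{\rho/2}(x)$ throughout $[0,T]$. The same holds for $Y^{-,\rho,x}$ if $\rho\ge CL$. Moreover $\P(X^+_t(x)\ne\eta_t(x))\le e^{-r}$ for $t\ge e^{\sqrt L}$.
\end{lmm}
\pf The first claim follows from (C1)--(C3) and the Peierls estimate for $\eta$.

In $Q=Q_{5L}$ with minus boundary conditions, $|\partial E|\ge6|E|/(10L+1)$, with equality for $E=Q$. Thus $\F(E)\ge\F(Q)+h|Q\setminus E|/3$. Lemmas~\ref{quasi} and~\ref{dens}(a) give $|Q\setminus E|\le CL^3/\beta$, except with probability $e^{-L^2}$. By Lemma~\ref{dens}(b), a minus path crosses $Q_{L/2}\setminus Q_{L/4}$ with probability at most $e^{-c\beta L}$. By FKG this holds for all boundary conditions.

A minus path of diameter $\rho/5$ crosses $c\rho/L$ such annuli, centred on a grid of mesh $L/4$ and lying in disjoint translates of $Q$. These can be chosen in at most $\poly\cdot C^{\rho/L}$ ways. So, away from the boundary of $Q_\rho(x)$, such a path has probability at most $\poly\cdot e^{-c\beta\rho}$. Then (C1)--(C3) give the second claim.

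Finally, $X^+$ is below the process in $Q_r(x)$ with plus boundary and initial conditions. That process has coalesced with $Y^{+,r,x}$ by time $e^{\sqrt L}$, except with a negligible probability.\qed

\medskip
Let $\zeta$ be a process started at time $s$ from minus spins on its free sites, and let $B$ be its set of frozen plus sites. Its {\it $\rho$-shield\/} is the set of its free sites at distance $\rho+1$ from $B$.

\begin{lmm}\label{shield}
Let $X$ be a process with field $h$ and without frozen minus sites. Suppose that $X(x)\ge\eta(x)=Y^{+,\rho,x}(x)$ for all $x$ in the $\rho$-shield, throughout $[s,s']$. Then throughout $[s,s']$ we have $X\ge\zeta$ at all sites at distance more than $\rho$ from $B$.
\end{lmm}
\pf For $x$ in the shield, $Q_\rho(x)$ avoids $B$. Hence $\zeta(x)\le Y^{+,\rho,x}(x)\le X(x)$. Beyond the shield the initial and boundary values of the two processes are then ordered.\qed

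\section{Growth estimates}\label{growth}

We fix a small absolute constant $\epsilon_0$. It will be required to be smaller than a quarter of some constants $c$ that do not depend on it. We then choose $\kappa$ and $\delta_1$ much smaller than $\epsilon_0$, and $\beta_0$ last. Constants that depend on $\kappa$ or $\delta_1$ are written $C'$.

\subsection{Tubes at equilibrium}

A {\it tube\/} is a set $\Lambda=[-2H,2H]\times\Sigma$ with $H=L^{200}$. We use two cross-sections. The {\it brick\/} has $\Sigma=[1,w]\times[1,L]$ with $w=(2+\kappa)L$, and its {\it floor\/} is the side $x_3=0$ of the outer boundary $\partial\Sigma$. The {\it column\/} has $\Sigma=[1,5L]^2$ and no floor. A {\it line\/} is a line parallel to $e_1$, indexed by $y\in\Sigma\cup\partial\Sigma$.

For $2L\le n\le L^{150}$ we define an environment $\xi_n$ by giving each line a threshold $\theta(y)$. Boundary lines are plus for $x_1\le\theta(y)$ and minus beyond. Interior lines carry the field $h$ for $x_1\le\theta(y)$ and no field beyond. The back end of the tube is plus and the front end is minus. The thresholds are as follows.
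\begin{itemize}
\item On boundary lines outside the floor, $\theta(y)\in[-\delta L,0]$ does not depend on $n$, and each value is taken at most $C$ times.
\item On the floor, $\theta(y)=n+\delta L+\lfloor\delta x_2\rfloor$.
\item On interior lines, $\theta(y)=n+\lfloor\delta(L-x_3)\rfloor$ for the brick and $\theta(y)=n$ for the column.
\end{itemize}
We write $\mu_n,Z_n,W_n,\F_n$ for the associated quantities. Let $I\subset\Lambda$ be the region where the field is $h$, and $E_u$ the slice of $E$ at $x_1=u$. For $S\subset\Sigma$, let $e_u(S)$ be the number of disagreeing bonds within the slice $u$, boundary bonds included, minus the total field on $S$. Then $\F_n(E)$ is the sum of the $e_u(E_u)$ and of the number of plaquettes of $\partial E$ normal to $e_1$. We have
\begin{equation}\label{stab}
\Delta_u:=e_u(E_u)-e_u(I_u)\ge c\kappa h\,d_u,\qquad d_u:=|E_u\triangle I_u|.
\end{equation}
To see this for the brick and $u\ge1$, note that each vertical row above a plus floor site contains a disagreeing bond. A horizontal row with $k$ plus sites contains at least $2k/w$ of them. Both bounds are equalities for $I_u$, and $h-2/w\ge c\kappa h$. For the column use $\Per(S)\ge4|S|/(5L)$, where $\Per$ is the planar perimeter. For $u\le0$, the additional plus boundary sites can only increase $\Delta_u$.

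For the brick, let $b_u$ be the number of boundary sites at which the slices $u$ and $1$ differ. Direct computation gives
\begin{equation}\label{marg}
e_u(I_u)+b_u\le w\quad\hbox{for all }u,\qquad e_u(I_u)=w-\kappa L\quad\hbox{for }1\le u\le n.
\end{equation}
Let $V_{u,v}$ be the number of plaquettes of $\partial E$ normal to $e_1$ between the slices $u$ and $v$.

\begin{lmm}\label{regular}
Except with $\mu_n$-probability $e^{-r}$, the skeleton is {\rm regular}. This means that it satisfies the bound of Lemma~\ref{dens}(a) for all $\rho\in[r,L]$, that $\partial E\subset\{-L^4\le x_1\le n+L^4\}$, and that
\begin{align}
\sum_{u<z<v}\Delta_z+V_{u,v}&\le|I_u\triangle I_v|+d_u+d_v+\frac C\beta L(v-u+L),&&-H\le u<v\le H,\label{win1}\\
\sum_{u\le z\le u+L}\Delta_z&\le C'L^2/\sqrt\beta,&&|u|\le H/2.\label{win2}
\end{align}
The last two bounds fail with probability at most $e^{-L^2}$.
\end{lmm}
\pf Apply Lemma~\ref{quasi} to $U=(E\triangle I)\cap\{u<x_1<v\}$ with $s=L^2/\beta$. Let $\cl P$ consist of the boundary of this window and of the part of $\partial I$ in it. Lemma~\ref{dens}(a) at scale $L$ gives $|\partial U|+|\cl P|\le CL(v-u+L)$, and \eqref{win1} follows.

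Since $V_{u,v}\ge|I_u\triangle I_v|-d_u-d_v$, we get
$$\sum_{u<z<v}\Delta_z\le2(d_u+d_v)+CL(v-u+L)/\beta.$$
With $v-u=\sqrt\beta L$, this shows that each interval of that length contains a slice with $\Delta_z\le CL/\sqrt\beta$. By \eqref{stab} this slice has $d_z\le C'L^2/\sqrt\beta$. Using the same inequality between two such slices gives \eqref{win2}.

Next take $U=E\cap\{x_1>n+L^3\}$, and let $\cl P$ be the cross-section at the start of this region. Flipping $U$ gains at least $|\partial U|-2|\Sigma|$, so $|\partial U|\le CL^2$. A $*$-connected component of $U$ that reaches $n+L^4$ is therefore bounded by whole contours of $E$. Flipping it gains its boundary area, which is larger than $r$. This contradicts Lemma~\ref{quasi} with $\cl P=\emptyset$ and $s=r/2$. The argument at the back is the same, with $E$ replaced by its complement.\qed

\subsection{Moving the front}

Let $a:\Sigma\to[-H/2,H/2]\cap\Z$. We extend $a$ to each boundary line by its value on the adjacent interior line. The {\it cut\/} of $a$ is the boundary of $\{x_1>a(y)\}$ inside the tube. We obtain $E^{+a}$ from $E$ by doubling the site $a(y)$ and deleting the site $H$ on each line, the sites in between being shifted. We obtain $E^{-a}$ by deleting $a(y)$ and doubling $H$. The environments $\xi_n^{\pm a}$ are defined in the same way. The {\it load\/} of a set $\cl C$ of plaquettes is $\sum_{p\in\partial E}e^{-{\rm dist}(p,\cl C)}$.

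\begin{lmm}\label{surgery}
Let the cut of $a$ have area at most $CL^2$, and set $\xi'=\xi_n^{\pm a}$. For each skeleton $F$ of $\xi'$,
$$\sum_E W_n(E)\,e^{-2\beta[\F_{\xi'}(E^{\pm a})-\F_n(E)]}\le e^{C(N+L)}\,W_{\xi'}(F).$$
The sum is over the regular $E$ for which the cut has load at most $N$ and $E^{\pm a}$ has skeleton $F$.
\end{lmm}
\pf Let $k$ be the area of the contours erased from $E^{\pm a}$, so that $\F_{\xi'}(F)\le\F_{\xi'}(E^{\pm a})-k/2$. Match each new site with the old site from which it is copied, and match the added sites with the deleted ones.

Consider a site at distance $i$ from the cut and $j$ from $\partial E$, and disregard the erased contours for the moment. The data around the site and around its partner agree up to distance $i-2$. Apart from the field they also agree up to distance $j-2$, possibly after a spin flip. By (E1) and (E2) the two values of $\psi$ differ by at most $Ce^{-4\max(i,j)}+Che^{-4i}$. The sum of these errors is at most $C(N+L)$. The erased contours add at most $Ck$.

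It remains to count the preimages of $F$. Let $\cl B$ be the set of plaquettes of $\partial E$ that are within distance $2$ of the cut or whose image is erased. Then $|\cl B|\le CN+k$, and $\partial E\setminus\cl B$ can be read from $F$. Each component of $\cl B$ is a whole contour of $E$, or touches one of the at most $CN$ plaquettes of $\partial E\setminus\cl B$ within distance $4$ of the cut. By $(*)$ there are at most $C^{N+k}$ choices. Summing over $k$ concludes the proof.\qed

\medskip
Let $b(a)$ be the number of frozen sites at which $\xi_n^{+a}$ and $\xi_{n+1}$ differ.

\begin{lmm}\label{sweep}
There is a family of at most $e^{C\ln^2L}$ functions $a$, with cuts of area at most $CL^2$, that contains for each regular $E$ a sequence $a_0,\dots,a_m$ with $m\le\poly$ and the following properties.
\begin{itemize}
\item[i.] The function $a_0$ is a constant larger than $n+2L^4$, and $a_m$ is a constant smaller than $-2L^4$.
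\item[ii.] The region $\{x_1>a_i(y)\}$ increases at each step by a box with sides at most $3r$.
\item[iii.] All cuts have load at most $C'L$ for the brick, and $CL$ for the column.
\item[iv.] For all $a=a_i$, the quantity $\F_{\xi_n^{+a}}(E^{+a})-\F_n(E)+b(a)$ is at most $w+C\delta_1L$ for the brick, and $CL$ for the column.
\end{itemize}
\end{lmm}
\pf We first explain how to sweep a box with longest side $s\le CL$. Split this side in its middle third, by the plane whose part in the box has the smallest load. By averaging and the density bound, this load is at most $Cs$. Sweep the two halves in turn, the front one first if the plane is normal to $e_1$. Stop splitting when all sides are at most $3r$. At any moment only the $C\ln L$ splitting faces along one branch of the recursion are in use, and their total load is at most $Cs$.

Next we bound the energy. Let $S=\{y:(a(y),y)\in E\}$ be the doubled slice. Let $e^a(S)$ be its slice energy, with the field and boundary spins read at $(a(y),y)$. Doubling does not change the number of plaquettes normal to $e_1$. Comparing neighbouring lines gives
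\begin{equation}\label{incr}
\F_{\xi_n^{+a}}(E^{+a})-\F_n(E)\le e^a(S)+2N_\perp .
\end{equation}
Here $N_\perp$ counts, for each pair of neighbouring lines $y,y'$, the plaquettes of $\partial E$ on these lines that are normal to $e_1$ and lie between $a(y)$ and $a(y')$. It is at most $C$ times the load of the {\it lateral\/} part of the cut, that is, of the part parallel to $e_1$.

For the column, choose slices of load at most $CL$ at spacings between $L$ and $3L$, and sweep the boxes between them from front to back. Since $b(a)\le CL$, all the claims follow.

For the brick, set $\rho=\delta_1^2L$. By \eqref{stab}, \eqref{win2} and averaging, there are slices, called {\it stations}, at spacings between $\rho$ and $3\rho$, with load at most $C'L$ and with $\Delta_u\le\rho$ and $d_u\le\rho L$. By \eqref{win1} and \eqref{win2}, the slab between two consecutive stations $u_1<u_2$ contains at most $C\rho L$ plaquettes of $\partial E$. We can therefore divide it by planes normal to $e_2$ and to $e_3$, at spacings between $\delta_1L$ and $3\delta_1L$, each with load at most $C\delta_1L$ in the slab. Sweep the resulting cells in lexicographic order, and the slabs from front to back.

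Each cut is contained in two stations, four of these planes and one branch of splitting faces. This gives i--iii, the size of the family, and $N_\perp\le C\delta_1L$.

The environments of the slices between $u_1$ and $u_2$ differ at $C\rho$ boundary sites and, in the field, at $C\rho L$ sites at most. So $e^a$, $e_{u_2}$ and $e:=e_{u_1}$ differ by at most $C\rho$. By definition $\xi_{n+1}$ shifts the floor but not the other boundary lines. Thus $b(a)$ is the number of boundary lines whose spin at $a(y)$ differs from their spin at $1$, and $b(a)\le b_{u_1}+C\rho$.

Let $Y\subset\Sigma$ be the cross-section of the current cell. Let $\bar a$ be equal to $u_2$ on $Y$ and to $a$ elsewhere, so that it takes only the values $u_1$ and $u_2$. Let $\bar S$ be its doubled slice, and $\bar S'$ the slice obtained by exchanging the two values. The two regions are separated by four planes of small load, hence
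$$e(\bar S)+e(\bar S')\le e(E_{u_1})+e(E_{u_2})+C\delta_1L .$$
As $e(\bar S')\ge e(I_{u_1})$ by \eqref{stab}, we obtain $e(\bar S)\le e(I_{u_1})+C\delta_1L$.

A station has perimeter at most $C\delta_1L$ inside $Y$, since otherwise emptying $Y$ would contradict \eqref{stab}. The splitting faces contribute at most $C\delta_1L$ to the perimeter of $S$. So $e(S)\le e(\bar S)+C\delta_1L$. Now iv follows from \eqref{marg} and \eqref{incr}.\qed

\medskip
We set $\Theta=e^{\epsilon_0\beta L}$ for the brick and $\Theta=e^{C\beta L}$ for the column. Let $P^n_t$ be the semigroup of the dynamics in $\xi_n$.

\begin{prp}\label{step}
For each increasing function $f$ with values in $[0,1]$,
$$\mu_{n+1}(f)\le\mu_n\bigl(P^{n+1}_\Theta f\bigr)+e^{-r/2}.$$
\end{prp}
\pf For the column, $Z_{n+1}\le e^{C\beta L}Z_n$ by direct comparison of weights. For the brick, a regular skeleton of $\xi_{n+1}$ has a slice $u\in[1,L]$ of load at most $CL$. Deleting it turns $\xi_{n+1}$ into $\xi_n$ and lowers $\F$ by at least $e_u(E_u)\ge w-\kappa L$. Lemma~\ref{surgery} gives
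\begin{equation}\label{norm}
Z_{n+1}\le e^{-2\beta(w-\kappa L)+CL}Z_n.
\end{equation}

For $E$ regular and $a$ in its sequence, let $\pi^{E,a}$ be the Gibbs measure of $\xi_n^{+a}$ conditioned on having the same skeleton as $E^{+a}$. The field of $\xi_n^{+a}$ is at most that of $\xi_{n+1}$. So the weight of any configuration in the former is at most $e^{2\beta b(a)}$ times its weight in the latter. By Lemmas~\ref{surgery} and~\ref{sweep} and the bounds on $Z_{n+1}$, for each fixed $a$,
\begin{equation}\label{cong}
\sum_{E:\ a\hbox{\scriptsize\ occurs for }E}\mu_n(E)\,\pi^{E,a}\le\Theta^{1/3}\mu_{n+1}.
\end{equation}
For the brick, the terms $2\beta w$ cancel and the exponent is at most $C\beta(\kappa+\delta_1)L+C'L$.

The function $G=P^{n+1}_\Theta f$ is increasing. By the spectral theorem, its Dirichlet form for $\mu_{n+1}$ is at most $1/\Theta$. For a cube $B$ of side $Cr$, let ${\rm osc}_BG(\sigma)$ be the oscillation of $G$ over the configurations equal to $\sigma$ outside $B$. Changing these spins one at a time gives
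$$\mu_{n+1}({\rm osc}_BG)\le e^{C\beta r^3}\Theta^{-1/2}.$$
The data of $\pi^{E,a_i}$ and $\pi^{E,a_{i+1}}$ agree outside a cube of side $Cr$. By (E3), for a slightly larger cube $B$,
$$\bigl|\pi^{E,a_i}(G)-\pi^{E,a_{i+1}}(G)\bigr|\le\pi^{E,a_i}({\rm osc}_BG)+e^{-r}.$$
Sum over $i$, average over $E$, and use \eqref{cong} with a sum over all $a$ and $B$. We find that the averages of $\pi^{E,a_0}(G)$ and of $\pi^{E,a_m}(G)$ differ by at most $\poly\cdot e^{-r}$.

The first average is $\mu_n(G)$, up to $e^{-r}$. For $a_m$, the environment is the one, $\xi'$, in which all thresholds are increased by one, and the skeleton is $E+e_1$. By (E1), the ratio $W_{\xi'}(E+e_1)/W_n(E)$ does not depend on the regular skeleton $E$, up to a factor $1\pm e^{-L}$. Lemma~\ref{regular} also applies to $\xi'$. So the second average is $\mu_{\xi'}(G)$, up to $Ce^{-r}$. Finally $\xi'\ge\xi_{n+1}$, so $\mu_{\xi'}(G)\ge\mu_{n+1}(G)=\mu_{n+1}(f)$.\qed

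\medskip
Let $N\le L^{100}$. The {\it tube process\/} $\zeta$ has field $h$, and its free sites are those of a tube with $x_1\ge1$. Its frozen plus sites are the sites of the tube and of its boundary with $x_1\le0$, and the floor sites with $x_1\le N$. It starts from minus spins. Its {\it core\/} is the set of free sites with $x_1\le N-6\delta L$ at distance more than $\delta L+2$ from the boundary lines.

\begin{prp}\label{tube}
Let $T=L^{101}\Theta\le T'$. We have $\zeta\ge\eta$ on the core throughout $[T,T']$, except with probability $e^{-r/3}+\poly\cdot(1+T'-T)e^{-c\beta L}$.
\end{prp}
\pf Translate the tube so that its frozen part is $\{x_1\le3L^4\}$. We compare $\zeta$ with $Y^{\xi_{n_0}}$ for $n_0=2L$. If $x_1>3L^4$, then $\zeta(x)$ is above the zero-field process in $Q_{2r}(x)\cap\Lambda$ with minus boundary and initial conditions. That process is stationary by time $e^{\sqrt L}$, except with a negligible probability. It then agrees at $x$ with $Y^{\xi_{n_0}}$, except with probability $Ce^{-r}$. This follows from Lemma~\ref{regular} and (C1)--(C2) with the signs exchanged. Hence $\zeta\ge Y^{\xi_{n_0}}$ at time $e^{\sqrt L}$, except with probability $\poly\cdot e^{-r}$.

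From this state of $Y^{\xi_{n_0}}$, run the dynamics in $\xi_{n_0+1},\xi_{n_0+2},\dots,\xi_n$, each for a time $\Theta$, where $n=3L^4+N-4\delta L$. The resulting process is below both $\zeta$ and $Y^{\xi_n}$. By Proposition~\ref{step} and monotonicity, its final one-site probabilities are within $\poly\cdot e^{-r/2}$ of those of $\mu_n$. By (C2) it then equals $Y^{\xi_n}$, except with probability $\poly\cdot e^{-r/2}$. From then on $\zeta\ge Y^{\xi_n}$.

For $x$ in the core, $Q_{\delta L}(x)\subset I$. By \eqref{stab} and \eqref{win2}, we have $|Q_{\delta L}(x)\setminus E|\le C'L^3/\sqrt\beta$, except with probability $e^{-L^2}$. Lemma~\ref{dens}(b) and (C1)--(C3) show that $Y^{\xi_n}(x)=Y^{+,\delta L,x}(x)\ge\eta(x)$ throughout $[T,T']$, with the stated error.\qed

\subsection{Solid points}

In this subsection $X$ is a process on $\Z^3$ with field $h$ and without frozen minus sites. We set $T_1=e^{C\beta L}$ and $T_2=e^{2\epsilon_0\beta L}$.

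\begin{lmm}\label{grow}
There is an absolute constant $K$ such that, if $X_0\ge Y_0^{-,KL,0}$, then $X_{T_1}\ge X^+_{T_1}$ on $Q_{20\ell}$ with a probability that goes to one.
\end{lmm}
\pf Let $T_1=3T$, where $T$ is the time of Proposition~\ref{tube} for columns. We have $X\ge Y^{-,KL,0}$ at all times. If $K$ is large, Lemma~\ref{plus} gives $X\ge\eta$ on $Q_{KL/2}$ throughout $[0,T_1]$, with high probability.

Consider all column processes in the directions $\pm e_1$ whose $KL$-shield lies in $Q_{KL/2}\cap\{x_1=0\}$. By Lemmas~\ref{plus} and~\ref{shield} and Proposition~\ref{tube} with $T'=T$, we get $X_T\ge\eta_T$ on $[-40\ell,40\ell]\times[-KL/3,KL/3]^2$. Hence $X$ stays above $Y^{-,KL/3,x}$ for $x$ on the axis of this rod. So it stays above $\eta$ on a rod of half the width until time $T_1$.

Repeat the argument from this rod in the directions $\pm e_2$, and then from the resulting plate in the directions $\pm e_3$. We obtain $X_{T_1}\ge\eta_{T_1}$ on $Q_{20\ell}$. There $\eta_{T_1}=X^+_{T_1}$ with high probability, by Lemma~\ref{plus}.\qed

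\medskip
A Euclidean unit vector is {\it tilted\/} if two of its coordinates are at least $1/L$ in absolute value.

\begin{lmm}\label{tilt}
Let ${\bf n}$ be tilted, and let $X$ have the frozen plus set $B=\{y\in Q_{L^8}:y\cdot{\bf n}\le-10\ell\}$. Then $X_{T_2}\ge X^+_{T_2}$ on $Q_\ell$, with a probability that goes to one uniformly in ${\bf n}$.
\end{lmm}
\pf By symmetry assume $n_3\ge n_1\ge n_2\ge0$. Set $J=L^5$ and $J'=Jn_3/n_1\le L^6$. Choose coordinates in which the origin becomes $(3J'/4,J/8,3J/4)$, and consider the box $[0,J']\times[0,J/4]\times[0,J]$. On its faces $x_3=0$ and $x_1=0$, the original scalar product with ${\bf n}$ is at most $-3n_3J/8$. So the $2L$-neighbourhoods of these faces lie in $B$. Let
$$B_j=[0,J'-10j\delta L]\times[10j\delta L,\ J/4-10j\delta L]\times[0,jL/2],\qquad 0\le j\le2J/L,$$
and let $T$ be the time of Proposition~\ref{tube} for bricks. We show by induction that $X\ge\eta$ on $B_j$ throughout $[jT,T_2]$. This is clear for $j=0$.

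At time $jT$ start brick processes with their floor at height $jL/2-3\delta L$ and their frozen part in $\{x_1\le-3\delta L\}$. Let the floor end $3\delta L$ before the front of $B_j$. Use all lateral positions within the range of $B_j$. The $\delta L$-shields lie in $B\cup B_j$, and the cores cover $B_{j+1}\setminus B_j$. Lemmas~\ref{plus} and~\ref{shield} and Proposition~\ref{tube} give the induction step.

The total error is at most $\poly\cdot(e^{-r/3}+T_2e^{-c\beta L})$, which is small if $4\epsilon_0<c$. The last box contains the cube $Q_\ell$ of the original coordinates. We conclude as in Lemma~\ref{grow}.\qed

\medskip
We say that $x$ is {\it solid\/} at time $t$ if $X_u\ge X^+_u$ on $Q_\ell(x)$ for some $u\le t$. Then $X\ge Y^{-,\ell,x}$ from time $u$ on. Let $t_*=e^{L^{9/4}}$. Let $\cl G$ be the event that, for all $x\in Q_{t_*}$ and $t\le t_*$:
\begin{itemize}
\item $Y_t^{+,\ell/8,x}(x)=\eta_t(x)$;
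\item $Y^{-,\ell,x}_t=\eta_t$ on $Q_{\ell/2}(x)$;
\item $Q_{\ell/2}(x)$ contains a connected set of $64L^3$ plus sites of $\eta_t$.
\end{itemize}
By Lemma~\ref{plus} and the Peierls estimate, $\P(\cl G^c)\le e^{-L^3}$. All times and positions below are within the range of $\cl G$. On $\cl G$, once $x$ is solid, $X\ge\eta$ on $Q_{\ell/2}(x)$ at all later times.

\begin{lmm}\label{restart}
Let $s$ be a stopping time, and let $B$ be a set determined at time $s$. Suppose that each site within distance $\ell/4$ of $B$ is within distance $\ell/2$ of a point that is solid at time $s$. Start at time $s$, from minus spins, the process $\zeta$ on $\Z^3$ with frozen plus set $B$. Define its solid points by comparison with the process started from plus spins at time $s$. On $\cl G$, each solid point of $\zeta$ at distance at least $2\ell$ from $B$ is solid for $X$.
\end{lmm}
\pf Apply Lemma~\ref{shield} with $\rho=\ell/8$. The process started from plus spins at time $s$ is above $X^+$.\qed

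\medskip
The solid points of $\zeta$ depend only on $B$ and on the randomness after time $s$. Using Lemmas~\ref{grow} and~\ref{tilt} in $L^3$ successive independent trials, we get the following.

\begin{cor}\label{rules}
On $\cl G$, each of the following holds except with probability $2^{-L^3}$.

{\rm(a)} If $x$ is solid at a stopping time $s$ and $3\ell\le|y-x|\le10\ell$, then $y$ is solid at time $s+L^3T_1$.

{\rm(b)} If ${\bf n}$ is tilted and all points of $\{y\in Q_{2L^8}(x):(y-x)\cdot{\bf n}\le-9\ell\}$ are solid at time $s$, then $x$ is solid at time $s+L^3T_2$.
\end{cor}

\section{Proof of Theorem~\ref{speed}}\label{pf1}

By Lemma~\ref{grow}, the origin is solid at time $T_1$ with high probability. Corollary~\ref{rules}(a) and a union bound then give the lower bound of the theorem.

For the upper bound, let $X^\circ$ be the process on $\Z^3$ with frozen plus set $Q_{\ell/8}$, started from minus spins. It is above $X$. Set $\tm=e^{15.2\beta L^2}$. Let $\tilde X\le X^\circ$ be the same process in $Q_{C\tm}$ with minus boundary conditions. Except with a negligible probability, the two agree on $Q_{2\tm}$ up to time $\tm$. The law of $\tilde X_t$ is decreasing. The upper bound thus follows from the next proposition.

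\begin{prp}\label{upper}
Except with probability $e^{-\beta L^2}$, for all $t\le\tm$, the supercritical clusters of $\tilde X_t$ are contained in the cube of radius $L^{11}+te^{-c\beta L}$ centred at the origin.
\end{prp}

\subsection{Survival of a minus layer}

We recall what we need on Dobrushin interfaces from \cite{Do}; see also \cite[Sections 1.3 and 2]{GL}. An interface $\cl I$ in a vertical cylinder is encoded by its standard walls. Two walls are {\it close\/} if they project on two points such that, above one of these points, the number of plaquettes of $\cl I$ is at least the square of their distance. This gathers the walls into {\it groups}. Deleting a group $F$ gives an interface whose area is smaller by the {\it excess\/} $m(F)$.

The projection of $F$ has diameter at most $Cm(F)$. At most $C^m$ groups of excess $m$ meet or surround a given vertical line. The heights of $\cl I$ on that line are bounded by the total excess of these groups.

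Dobrushin's main estimate is the following. Let $\varphi(p,\cl I)$ be a bounded function of a plaquette $p\in\cl I$. Suppose that $|\varphi(p,\cl I)-\varphi(p',\cl I')|\le Ce^{-k}$ whenever the $k$-neighbourhoods of $p$ and $p'$ are vertical translates of each other. Then deleting $F$ changes $\sum_p\varphi(p,\cl I)$ by at most $Cm(F)$.

Let $\delta_2$ be a small absolute constant, $c_2$ a much smaller one, $\tau=e^{c_2\beta L}$ and $D=L^6$. Consider the slab $S=[1,\tau^2]^2\times[-2D,2D]$. Outside $S$, freeze the spins to plus where $|x_3|\ge D$ and to minus elsewhere.

\begin{lmm}\label{layer}
Let $\nu$ be a decreasing probability for this environment. Suppose that, except with probability $\tau^{-10}$, all plus clusters of $\sigma|_S$ have diameter less than $\delta_2L/4$. Start the dynamics from $\nu$. With probability at least $1/2$, up to time $\tau$, all plus clusters that meet $\{|x_3|\le D/2\}$ have diameter at most $L$.
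\end{lmm}
\pf {\it Two restricted sets.} Let $\cl R$ be the set of configurations with two disjoint interfaces, attached at the heights $\pm D$, such that:
\begin{itemize}
\item closed contours have diameter at most $\delta_2L$;
\item the groups that meet or surround any given vertical line have total excess at most $\delta_2L$.
\end{itemize}
Define $\cl R'\supset\cl R$ by requiring instead that closed contours and projections of groups have diameter at most $C_0\delta_2L$, and that each group has excess at most $L^4$. In $\cl R'$ the interfaces stay within $L^5$ of their levels.

If $C_0$ is a large absolute constant, any modification of a configuration of $\cl R$ inside a cube of side $\delta_2L$ lies in $\cl R'$. Indeed, only the contours that touch the cube are affected. A piece of interface that becomes a closed contour projects on the cube and on the walls that meet its projection. So the interface changes only within lateral distance $C\delta_2L$ of the cube. Moreover each vertical line meets at most $CL$ of its plaquettes, so closeness has range at most $C\sqrt L$.

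{\it The restricted ensemble.} Let $\pi$ be the Gibbs measure conditioned on $\cl R'$. Expand the closed contours with the cutoff $C_0\delta_2L\le L/100$. Separate the contributions of the two pure phases from those of the clusters that touch an interface. Up to a constant, the logarithm of the weight of the pair of interfaces becomes
$$-2\beta|\partial E|+\sum_{p\in\partial E}\varphi(p)+\sum_{x\in E\cap S}\phi(x_1,x_2)+o(1).$$
Here $\varphi$ is as above for each interface and $|\phi|\le3\beta h$. The $o(1)$ accounts for the clusters that join an interface to the other one or to the top or bottom of $S$.

Slicing horizontally, we see that deleting a group $F$ changes the third term by at most $3\beta h\cdot C_0\delta_2L\cdot m(F)$. It therefore multiplies the weight by at least $e^{\beta m(F)}$, and it preserves the conditions on groups in $\cl R'$. Hence given groups $F_1,\dots,F_k$ are all present with probability at most $\prod e^{-\beta m(F_i)}$. Given the interfaces, the closed contours satisfy the Peierls estimate. Thus
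$$\pi(\cl R^c)\le|S|e^{-c\beta\delta_2L}\le\tau^{-10}.$$

{\it Domination at time $0$.} We sample $\sigma$ from $\nu$ and $\sigma'$ from $\pi$ one site at a time, with common uniform variables. Let $O$ be the set of sites already sampled, $x$ the next one, and $Q$ the cube of side $\delta_2L$ centred at $x$. Let $q(\sigma_O)$ be the Gibbs probability of a plus at $x$, given the values $\sigma_O$ on $O\cap Q$ and minus spins on $S\setminus Q$. It is an increasing function.

Explore the plus clusters of $\sigma|_S$ that meet $S\setminus Q$. They do not contain $x$, unless one of them is {\it long}, that is, has diameter at least $\delta_2L/4$. Since $\nu$ is decreasing,
$$\nu(\sigma_x=+1\mid\sigma_O)\le q(\sigma_O)+\nu(\hbox{there is a long cluster}\mid\sigma_O).$$
Whenever $\sigma'$ can be changed on $Q\setminus O$ into a configuration of $\cl R$, its conditional law on $Q\setminus O$ is the Gibbs measure. Hence
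$$\pi(\sigma'_x=+1\mid\sigma'_O)\ge q(\sigma'_O)-\pi(\cl R^c\mid\sigma'_O).$$
So $\sigma\le\sigma'$, except with probability $2|S|\tau^{-10}$.

{\it Conclusion.} The dynamics restricted to $\cl R'$ is stationary under $\pi$. It coincides with the true dynamics as long as it stays in $\cl R$. It leaves $\cl R$ before time $\tau$ with probability at most $(1+\tau|S|)\tau^{-10}$, and $|S|\le\tau^5$. Configurations in $\cl R$ have the required property, and so do all smaller configurations.\qed

\subsection{Proof of Proposition~\ref{upper}}

Let $G_a$ be the decreasing event that the restriction of the configuration to $\{x_3>a\}$ has no supercritical cluster. At time $0$ it holds for $a=\ell$. Condition on $G_a$ at a time $m\tau$. We show that $G_{a+L^{10}}$ then holds throughout $[m\tau,(m+1)\tau]$, except with a very small probability. By monotonicity we may freeze $\{x_3\le a\}$ to plus.

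Fix a vertical cylinder whose base is a square of side $\tau^2$. In the configuration restricted to $\{x_3>a\}$, erase the plus clusters that meet the outside of the cylinder, and freeze this outside to minus. Call $X'$ the resulting process. Conditioning on the erased clusters shows that its initial law is decreasing. These clusters have diameter less than $64L^3$. So $X'$ agrees with the unmodified process in the central half of the cylinder for a time $\tau$, except with a negligible probability.

Consider in the cylinder $L^3$ translates $S_j$ of $S$, centred at the heights $a+10Dj$. In each of them run the dynamics of Lemma~\ref{layer} from the initial spins of $X'$. These processes are above $X'$ and use disjoint sets of clocks.

Condition on the initial spins in the other slabs. The marginal on $S_j$ is decreasing. The clusters that meet $S_j$ are too small to reach the other slabs or the level $a$, so they are subcritical. By Corollary~\ref{nuc} the hypothesis of Lemma~\ref{layer} holds. Therefore, except with probability $2^{-L^3}$, the conclusion of that lemma holds in at least one slab.

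No supercritical cluster of $X'$ then meets the middle of this slab. The first supercritical cluster above it must be created by a nucleation. By Corollary~\ref{nuc} this has probability at most $C\tau^5\tm e^{-63\beta L^2}$.

We sum over at most $C\tm^2$ cylinders, $\tm$ time steps and the six axis directions. The total error is at most $e^{-\beta L^2}$, since $\tm^4=e^{60.8\beta L^2}$. Finally, under $G_a$ no supercritical cluster reaches the height $a+64L^3+1$.\qed

\section{Proof of Theorem~\ref{cube}}\label{pf2}

We require from now on that $4\epsilon_0$ be smaller than the constant $c$ of Proposition~\ref{upper}.

\subsection{From supercritical clusters to solid points}

Let $K_2=2000$. A {\it fat slice\/} is a non-empty set $S$ of sites, contained in a square of side $K_2L$ parallel to a coordinate plane, that satisfies $\Per(S)\le h|S|$ and carries at most $L^2/100$ minus spins.

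\begin{lmm}\label{fat}
Consider a decreasing probability, and a site $x$ at distance more than $L^5$ from the frozen sites. The probability that $x$ is in a supercritical cluster while there is no fat slice in $Q_{L^5}(x)$ is at most $e^{-62\beta L^2}$.
\end{lmm}
\pf Let $\epsilon_1$ be a small absolute constant, and $\cl C_j$ the plus cluster of $x$ in $Q_j(x)$. For $j\ge L^4$ we have $|\cl C_j|\ge64L^3$. Volumes grow at most polynomially, so $|\cl C_{j+1}|\le(1+\epsilon_1h)|\cl C_j|$ for some $j\in[L^4,2L^4]$. Set $\cl C=\cl C_j$. The set $\cl B$ of bonds from $\cl C$ to plus sites outside $Q_j(x)$ satisfies $|\cl B|\le\epsilon_1h|\cl C|$.

A {\it small hole\/} is a $*$-connected component of the complement of $\cl C$ whose boundary has diameter at most $r$. Let $U$ be the union of $\cl C$ and its small holes. Fix $j$, $U$ and $\cl B$, and set $z=2\beta h/\epsilon_1$. Expand
$$e^{z|U\setminus\cl C|}=\prod_{\hbox{\scriptsize small holes }O}\bigl(1+(e^{z|O|}-1)\bigr).$$
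Apply Lemma~\ref{peierls} to each term, with $\Gamma$ made of $\partial U\setminus\cl B$ and of the boundaries of the selected holes. The sum of $(e^{z|O|}-1)e^{-2\beta|\partial O|}$ over the possible holes is at most $ze^{-\beta}|U|$. We get
$$\nu\bigl[{\bf 1}_{j,U,\cl B}\,e^{z|U\setminus\cl C|}\bigr]\le\exp\bigl\{-2\beta|\partial U|+2\beta(1+3\epsilon_1)h|U|\bigr\}.$$
By Markov's inequality and $(*)$, except with probability $e^{-62\beta L^2}$,
$$\Bigl(1-\frac C\beta\Bigr)|\partial U|+\frac h{\epsilon_1}|U\setminus\cl C|\le(1+3\epsilon_1)h|U|+31.1L^2 .$$
Since $h|U|\ge64L^2$, this gives $|\partial U|\le1.49\,h|U|$ and $|U\setminus\cl C|\le2\epsilon_1|U|$.

In one of the three directions, the perimeters of the slices of $U$ add up to at most $\frac23|\partial U|\le0.994\,h|U|$. Cut these slices along a grid of mesh $K_2L$. For a suitable position of the grid this adds at most $0.002\,h|U|$. So one of the pieces satisfies
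$$\Per(S)+10^{-3}h|S\setminus\cl C|/\epsilon_1\le h|S|.$$
It is a fat slice if $\epsilon_1$ is small enough.\qed

\medskip
Let $K_3=100(K+K_2)$ and $T_0=e^{\beta L^2/10}$. Let $\mu^-_y$ be the Gibbs measure in $Q_{KL}(y)$ with minus boundary conditions, extended by minus spins.

\begin{lmm}\label{extrude}
Consider the dynamics in a cube of side $K_3L$ with frozen outer boundary. Suppose that this boundary contains a fat slice within distance $K_2L$ of the centre of a face. Then there is a site $y$ of the cube such that, from any initial condition, each increasing event $\cl S$ holds at time $T_0$ with probability at least $e^{-\beta L^2/10}\mu_y^-(\cl S)$.
\end{lmm}
\pf Call a planar set {\it stable\/} if it minimizes $\Per(\cdot)-h|\cdot|$ among its subsets. Let $S$ be stable and contained in a square of side $K_3L$. Let $B=S\times[1,\epsilon_2L]$, where $\epsilon_2$ is a small absolute constant. Put plus spins on $S\times\{0\}$ and minus spins on the rest of the boundary. The full set $B$ then minimizes $\F$. Let $B^\circ$ be the set of sites of $B$ that do not touch $\partial B$. We claim that
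\begin{equation}\label{force}
\mu(\sigma=+1\hbox{ on }B\setminus B^\circ)\ge e^{-CL^2}.
\end{equation}

Let $Z^\pm(V)$ be the partition function in $V$ with $\pm$ boundary conditions, divided by the weight of the constant configuration. As $B$ is thin, the Peierls estimate holds in $V\subset B$ for all fields in $[-h,h]$. Integrating the derivative with respect to the field gives $Z^-(V)\le e^{h|V|}Z^+(V)$.

Sort the configurations by the union $\Gamma$ of the contours that touch $\partial B$. Let $E$ be the plus set when all other contours are erased. The class of $\Gamma$ has weight at most
$$e^{-2\beta\F(E)}Z^+(V_+)Z^-(V_-)\le e^{-2\beta\F(E)+h|B|}Z^+(B^\circ),$$
where $V_\pm\subset B^\circ$ are the sites on either side that do not touch $\Gamma$. We have $\F(E)\ge\max\{\F(B),|\Gamma|-h|B|\}$ and $|\partial B|+h|B|\le CL^2$. Summing over $\Gamma$ with $(*)$ proves \eqref{force}. Given the event in \eqref{force}, any further $k$ sites are all plus with probability at least $2^{-k}$, by FKG.

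By monotonicity we may start from minus spins. By censoring we may then update one block at a time. Each block of the above form is updated for a time $\poly\cdot e^{C\beta\epsilon_2L^2}$, which brings it within $e^{-L^3}$ of equilibrium. To {\it extrude\/} a stable set that carries plus spins means to update a stack of such blocks, of total height $10KL$, requiring the event in \eqref{force} for each. We extrude three times.
\begin{itemize}
\item The fat slice has a non-empty stable subset $S$. Since $\Per(S)\le h|S|$, this set contains a segment of length $4L$. Extrude $S$, and require in addition plus spins on the $4L\times10KL$ rectangle above the segment. The minus spins of the fat slice cost a factor at most $e^{4\beta L^2/100}$ in the first block.
\item This rectangle is stable, because $\Per(S')/|S'|$ is minimal over its subsets for the whole rectangle, and is less than $h$. Extrude it. The resulting plate has a square face of side $10KL$ that carries plus spins.
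\item This square is also stable. Extrude it.
\end{itemize}
There are at most $C$ blocks. If $\epsilon_2$ is small and then $\beta$ is large, the total time is at most $T_0$. The success probability is at least $2e^{-\beta L^2/10}$. Given success, and up to the mixing errors, the last stack is above a product of Gibbs measures with plus boundary conditions. It is therefore above $\mu^-_y$, for $y$ its centre.\qed

\medskip
Let $R_0$ be the smallest power of $2$ larger than $e^{\beta L^2/2}$.

\begin{prp}\label{foam}
Let $R_0\le R\le\tm/2$ and $t\le\tm$, and let $\cl U$ be the set of sites with $R-R/L\le|x|\le R$. Then
$$\P\bigl(\hbox{a supercritical cluster of $\tilde X$ leaves $Q_R$ by time $t$}\bigr)\le2\,\P\bigl(\hbox{a point of $\cl U$ is solid for $X^\circ$ at time $t+T_1$}\bigr)+o(1).$$
\end{prp}
\pf Let $\cl S$ be the set of configurations from which the dynamics of $X^\circ$ makes some point of $\cl U$ solid within time $T_1$, with probability at least $1/2$. This set is increasing. By Lemma~\ref{grow}, $\mu^-_y(\cl S)\ge1/2$ for $y\in\cl U$. Let $T_{\cl S}$ be the hitting time of $\cl S$ by $\tilde X$. By the strong Markov property and monotonicity, $\P(T_{\cl S}\le t)$ is at most the first term on the right-hand side. It remains to show that $\cl U$ is rarely crossed before $T_{\cl S}$.

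Let $\Phi$ be the event that there is a fat slice in the middle half of the shell $\cl U$. The law $\nu_s$ of $\tilde X_s$ killed at $T_{\cl S}$ is decreasing. Consider the tilings by cubes of side $K_3L$ separated by single planes. There are polynomially many of them, and each fat slice is placed as in Lemma~\ref{extrude} for one of them. Choose the tiling for which this happens with the largest $\nu_s$-measure, and censor all updates in its planes. Lemma~\ref{extrude} gives
$$\P(s<T_{\cl S}\le s+T_0)\ge e^{-\beta L^2/9}\,\nu_s(\Phi).$$
Integrating over $s$, we obtain
\begin{equation}\label{occ}
\E\int_0^{T_{\cl S}}{\bf 1}_\Phi(\tilde X_s)\,ds\le T_0e^{\beta L^2/9}\le e^{\beta L^2/4}.
\end{equation}

Let $\rho_s$ be the largest norm of a site in a supercritical cluster of $\tilde X_s$. By Corollary~\ref{nuc}, with high probability there is no nucleation before $\tm$. A site can then join a supercritical cluster only through a flip that is within distance $65L^3$ and adjacent to such a cluster. For $\rho_s$ to increase by $L^{20}$ in unit time, there must be a chain of $L^{16}$ successive rings, each within distance $CL^3$ of the previous one. With high probability this never happens before $\tm$.

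So, before it exceeds $R$, the process $\rho_s$ spends a time at least $R/L^{22}$ in the middle third of $[R-R/L,R]$. By Lemma~\ref{fat}, $\Phi$ holds at all these times, outside a set of times whose mean length is $o(1)$. Since $R/L^{22}\gg e^{\beta L^2/4}$, the bound \eqref{occ} and Markov's inequality conclude the proof.\qed

\subsection{Subadditivity}

Set $\cl K_R=[R-R/L,R]\times[0,R]^2$. Let $T(R)$ be the first time at which a point of $\cl K_R$ is solid for $X^\circ$, and $m(R)=\E[T(R)]$. The shell $\cl U$ is covered by $24$ images of $\cl K_R$ under the lattice symmetries. We only consider radii between $R_0$ and $e^{15.1\beta L^2}$.

Restarting $X^\circ$ at regular times gives $\P(T(R)>it)\le\P(T(R)>t)^i$. In particular
\begin{equation}\label{tail}
\P\bigl(T(R)>2i\,m(R)\bigr)\le2^{-i}.
\end{equation}
Hence a sum of $k$ independent copies of $T(R)$ exceeds $(1+u)k\,m(R)$ with probability at most $e^{-cu^2k}$, for $0<u\le1$.

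Corollary~\ref{rules}(a) bounds $m(R)$ from above. On $\cl G$, a solid point is within distance $\ell$ of a supercritical cluster, so Proposition~\ref{upper} bounds it from below:
\begin{equation}\label{mbounds}
\tfrac14\min\{Re^{c\beta L},\tm\}\le m(R)\le Re^{C\beta L}.
\end{equation}
We have $\cl K_R+\cl K_{R'}\subset\cl K_{R+R'}$. Use Lemma~\ref{restart} at the first solid point $x$ of $\cl K_R$, with $B=Q_{\ell/8}(x)$. On $\cl G$, the time $T(R+R')$ is then at most $T(R)$ plus an independent copy of $T(R')$, provided this sum is less than $t_*$. With \eqref{tail} and \eqref{mbounds} to control the exceptional events,
\begin{equation}\label{sub}
m(R+R')\le m(R)+m(R')+e^{-L^2}.
\end{equation}

Let $M$ be a power of $2$ in $[L^{10},2L^{10}]$. Set $R_j=M^jR_0$, $m_j=m(R_j)$ and $s_j=m_j/R_j$. By \eqref{sub}, the sequence $s_j$ is non-increasing up to negligible errors. By \eqref{mbounds} it lies between $1$ and $e^{C\beta L}$. Call $j$ {\it bad\/} if $s_{j+3}<(1-1/\ln L)s_j$. There are at most $C\beta L\ln L$ bad indices.

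For $t=e^{\lambda L^2}$ with $\lambda\in[\beta,15\beta]$, let $j$ be the first index with $m_{j+1}>t/M$. Then $Mm_j\le t\le2M^2m_j$. Let $\cl N_h$ be the set of $\lambda$ for which $j$ is bad. Its measure is at most
$$C\beta L\ln L\cdot\ln(2M)/L^2\le h\ln^3(1/h).$$
For $\lambda\notin\cl N_h$ we set
$$k=\lfloor t/m_j\rfloor\in[M,2M^2],\qquad R=kR_j .$$
By \eqref{mbounds}, $R\le4te^{-c\beta L}$. We fix $\epsilon\in(0,1/2)$.

\subsection{Outer bound}

Let $k'=\lfloor(1+\epsilon)k\rfloor$ and $R'=k'R_j$. Write $M^3=qk'+q'$ with $0\le q'<k'\le3M^2$. By \eqref{sub},
$$m_{j+3}\le q\,m(R')+q'm_j+1.$$
Since $j$ is not bad, $m(R')\ge(1-o(1))k'm_j$.

On the other hand, $k'$ successive restarts show that $T(R')\le(1+1/L)k'm_j$, except with probability $2e^{-L^3}$. By \eqref{tail}, the exceptional event contributes $o(k'm_j)$ to the mean. A non-negative variable whose mean is asymptotically equal to such an upper bound is concentrated. So $T(R')/(k'm_j)$ goes to one in probability.

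As $t+T_1\le k'm_j/(1+\epsilon/2)$, we get $\P(T(R')\le t+T_1)\to0$. By symmetry and Proposition~\ref{foam}, with high probability no supercritical cluster of $\tilde X$ leaves $Q_{R'}$ by time $t$. Hence $\cl D_t\subset Q_{(1+\epsilon)R}$.

\subsection{Inner bound}

{\it Smaller scales.} Let $R_0\le\rho\le R_j/2$. With probability at least $1/2$ we have $T(R_j)\le2m_j$. On $\cl G$, a supercritical cluster has then left $Q_\rho$ by time $2m_j$. Proposition~\ref{foam} and symmetry give $\P(T(\rho)\le3m_j)\ge1/120$. Therefore
\begin{equation}\label{mono}
m(\rho)\le360\,m_j.
\end{equation}

\smallskip\noindent{\it An octahedron is solid.} We return to the process $X$ of the theorem. With high probability the origin is solid at time $T_1$. Fix a site $z$ with $\|z\|_1\le(1-\epsilon/4)R$. We move towards $z$ from solid point to solid point.

Suppose that the current point is $y$ and that $v=z-y$ satisfies $|v|\ge2\rho$. A {\it step of size\/} $\rho$ is as follows. Take the image of $\cl K_\rho$ whose main axis carries the largest coordinate of $v$ and whose signs are those of $v$. Restart from $y$ with Lemma~\ref{restart}, and wait until the restarted process has a solid point in this image, translated by $y$. Given the past, the duration has the law of $T(\rho)$. The quantity $\sum_i\max(|v_i|,\rho)$, which is at least $3\rho$, decreases by at least $\rho-\rho/L$.

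We make steps of size $R_j$ as long as possible. There are at most $(1-\epsilon/5)k$ of them. We continue with the sizes $R_j/2,R_j/4,\dots,R_0$, with at most $10$ steps of each size. We cover the remaining distance, at most $2R_0$, with Corollary~\ref{rules}(a).

By \eqref{tail} and \eqref{mono}, on $\cl G$ and except with probability $e^{-cL^3}$, these three stages last at most
$$(1-\epsilon/6)km_j,\qquad L^6m_j\qquad\hbox{and}\qquad R_0e^{C\beta L}.$$
The last two are $o(t)$. A union bound over $z$ shows that, with high probability, all sites with $\|z\|_1\le(1-\epsilon/4)R$ are solid at time $(1-\epsilon/7)t$.

\smallskip\noindent{\it The corners are filled.} Let $\varrho=L^{20}$. In $\mathbb R^3$, let $\cl O$ be the octahedron $\{\|z\|_1\le(1-\epsilon/4)R-2\varrho\}$, let $\cl Q$ be the cube $\{|z|\le(1-\epsilon/2)R\}$, and let $\cl B$ be the Euclidean ball of radius $\varrho$. Consider the convex sets
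$$\cl A_s=(1-s)\cl O+s\cl Q+\cl B,\qquad0\le s\le1.$$
The sites of $\cl A_0$ are solid. At a unit vector ${\bf n}$, the derivative in $s$ of the support function of $\cl A_s$ is
$$(1-\epsilon/2)R\,\|{\bf n}\|_1-\bigl((1-\epsilon/4)R-2\varrho\bigr)\|{\bf n}\|_\infty .$$
It is at most $2R$, and it is negative unless ${\bf n}$ is tilted.

Suppose that the sites of $\cl A_s$ are solid, and let $x$ be a site of $\cl A_{s+1/(2R)}\setminus\cl A_s$. Let $y$ be its Euclidean projection on $\cl A_s$, and ${\bf n}$ the direction of $x-y$. The support function has increased in this direction, so ${\bf n}$ is tilted. Also $\|x-y\|_2\le1$. The set $\cl A_s$ contains the ball of radius $\varrho$ centred at $y-\varrho{\bf n}$. This ball contains $\{z\in Q_{2L^8}(x):(z-x)\cdot{\bf n}\le-9\ell\}$. By Corollary~\ref{rules}(b), $x$ is solid after a further time $L^3T_2$.

By a union bound, with high probability all sites of $\cl A_1\supset Q_{(1-\epsilon)R}$ are solid after a time
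$$2RL^3T_2\le8L^3te^{(2\epsilon_0-c)\beta L}=o(t).$$
On $\cl G$ we conclude that $X_t\ge\eta_t$ on $Q_{(1-\epsilon)R}$. None of the error bounds depends on $\lambda$ or on $A$.\qed

\end{document}
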